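# Anosov's conjecture for pinched Finsler spheres of even dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed Finsler manifold of dimension $n\ge3$, with reversibility $\lambda$ and flag curvature $(\lambda/(1+\lambda))^2<K\le1$, has at least $n$ prime closed geodesics. No nondegeneracy is assumed. The best previous bound on $S^n$ was $\lfloor n/2\rfloor+1$. On even-dimensional spheres our bound is sharp, and it proves Anosov's conjecture under this pinching.

## 1. Introduction

Closed geodesics are counted up to a shift of parameter. A closed geodesic is *prime* if it is not an iterate of a shorter one. Katok [K, Z] constructed Finsler metrics on $S^n$, arbitrarily close to the round one, with exactly $2\lfloor(n+1)/2\rfloor$ prime closed geodesics. Anosov [A] conjectured that this number is minimal. Bangert and Long [BL] proved this for $n=2$.

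For $n\ge3$ the problem has mostly been studied under Rademacher's version of quarter pinching,
$$\Big(\frac{\lambda}{1+\lambda}\Big)^2<K\le1,\qquad \lambda=\max\{F(-v):F(v)=1\}.\tag{P}$$
The following is known on $S^n$.

* For *bumpy* metrics satisfying (P), the conjecture was proved by Wang [W1]; see also [DLW].
* For arbitrary metrics satisfying (P), Rademacher [R3] obtained $n/2-1$ prime closed geodesics, Duan [D] obtained three, and Wang [W2] obtained $\lfloor(n+1)/2\rfloor$. Dong and Duan [DD] recently obtained $n/2+1$ for even $n$. The conjectured bound was open already on $S^4$.
* Duan and Xie [DX] obtained $n$ prime closed geodesics for $n\ge4$ when $\big(\frac{2n-3}{n-1}\big)^2\big(\frac{\lambda}{1+\lambda}\big)^2<K\le1$ and $\lambda<\frac{n-1}{n-2}$. This pinching constant tends to $1$ as $n\to\infty$.

**Theorem A.** *A closed connected Finsler manifold $M$ of dimension $n\ge3$ satisfying (P) has at least $n$ prime closed geodesics. In particular, Anosov's conjecture holds for every metric satisfying (P) on an even-dimensional sphere.*

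Katok's metrics near the round one satisfy (P) after rescaling. So the bound is attained for every even $n$.

**Theorem B.** *Suppose in addition that $n$ is odd, $M$ is simply connected, and every closed geodesic with integer mean index has nullity at most one. Then there are at least $n+1$ prime closed geodesics.*

For odd $n$ without the nullity hypothesis, our bound is one short of Anosov's number. We make no claim about the conjecture without curvature or index hypotheses.

Write $L,i,\nu,\hat\imath$ for length, Morse index, nullity and mean index. Nondegenerate means $\nu=0$. Both theorems follow from the next one.

**Theorem C.** *Let $(M,F)$ be a Finsler manifold homeomorphic to $S^n$, $n\ge3$, with finitely many prime closed geodesics. Assume that $i(\gamma)\ge n-2$ and $\hat\imath(\gamma)>n-1$ for every closed geodesic $\gamma$.*

1. *There are $n$ prime closed geodesics, no two of which are related by an isometry.*
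2. *If $n$ is odd and $\nu(\gamma)\le1$ whenever $\hat\imath(\gamma)\in\mathbb Z$, there are at least $n+1$ prime closed geodesics.*

*Proof of Theorems A and B.* The universal cover $\tilde M$ is compact and satisfies (P). It is a homotopy sphere [R2], hence homeomorphic to $S^n$. Its closed geodesics satisfy $i\ge n-1$ and $\hat\imath>n-1$, by [R2] and [R3, Lemma 2]. Two prime closed geodesics of $\tilde M$ cover the same one in $M$ only if a deck transformation relates them. If $\tilde M$ has infinitely many, so does $M$. Otherwise apply Theorem C to $\tilde M$. ∎

**Method and credit.** The plan comes from Wang's recent stability theorem for bumpy metrics [W3]. There the Morse inequalities become equalities. An exact count in the window of a common index jump [LZ, DLW] then forces a geodesic of extreme index, and the count is repeated at the opposite jump.

Wang obtains the equalities by assuming bumpiness and the exact number of geodesics. We obtain them from Smith theory: a bounded rank that cannot decrease under $t\mapsto pt$ is constant on long intervals. This mechanism was used by Çineli, Ginzburg and Gürel [CGG] for star-shaped hypersurfaces. It was also used in [O, CDZ] for Riemannian metrics, where reversal of loops is essential.

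The new ingredient is to apply it to a mapping cone comparing a sublevel set with a truncation of the cochains of the whole loop space. Each step of the truncation enters the Morse equalities with a sign opposite to that of a geodesic. The steps on either side of the jump force the $n$ geodesics to exist.

## 2. Notation and standard facts

From now on $(M,F)$ is as in Theorem C, and $e=n-1\ge2$. Coefficients are in $\mathbb F_p$, for an odd prime $p$ chosen at the end of §3. The *slope* of a closed geodesic is $\hat\imath/L$. There are finitely many slopes, all positive.

Let $\Lambda=H^1(S^1,M)$ and $\Lambda^t=\{L<t\}$. Fix $o\in M$, also viewed as a constant loop. The group $G=\mathbb Z/p\subset S^1$ acts by rotation, and $p$-fold iteration identifies $\Lambda^{t/p}$ with the fixed set $(\Lambda^t)^G$.

The energy sublevel $\{\int F(\dot\gamma)^2<t^2\}$ includes into $\Lambda^t$ by a weak equivalence. To see this, replace a compact family by broken geodesics and make the durations of the pieces nearly proportional to their lengths. So we may use Morse theory of the energy and its finite-dimensional $G$-invariant models.

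### 2.1. Local Morse theory

We use Gromoll–Meyer theory [GM], in its Finsler form [R1, Lu]. A closed geodesic $\gamma$ of multiplicity $m$ has a local Morse pair $(A,A')$ with a $\mathbb Z/m$-action, taken in a slice to its $S^1$-orbit. The following hold.

* The relative cohomology across a critical length, ordinary or $G$-equivariant, is the direct sum of the cohomologies of $S^1\times_{\mathbb Z/m}(A,A')$ over the geodesics of that length.
* $H^*(A,A')$ is supported in degrees $[i(\gamma),i(\gamma)+\nu(\gamma)]$. Its dimension is bounded independently of $\gamma$.
* $H^*(A,A')$ has total dimension at most one if it is nonzero in degree $i(\gamma)+\nu(\gamma)$, or if $\nu(\gamma)\le1$.

Put $\bar H^*(\gamma)=H^*(A,A')^{\mathbb Z/m}$.

We also use the index bounds [Lo, Theorem 10.1.2]
$$\hat\imath-e\le i\le i+\nu\le\hat\imath+e.\tag{1}$$
*Equality on the right implies $\nu\ge e$.* Indeed, Long's normal form formulas [Lo, §8.3] give
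$$i+\nu-\hat\imath=p_0+p_++\sum_{j=1}^r(1-\theta_j/\pi),$$
where $0<\theta_j<2\pi$, $p_0+p_++r\le e$ and $p_0+p_+\le\nu$. Equality forces $r=0$ and $p_0+p_+=e$.

### 2.2. Equivariant cohomology

Let $Z$ be a bounded-below cochain complex of $\mathbb F_p[G]$-modules, and let $\zeta$ generate $G$. Then $H_G^*(Z)$ is the cohomology of the double complex $Z\to Z\to Z\to\cdots$, whose arrows alternate between $1-\zeta$ and $\sum_i\zeta^i$. Shifting by two columns defines an operator $u$ of degree two. For singular cochains this is Borel cohomology. "Rank" means rank over $\mathbb F_p[u]$.

**Lemma 1.** *If $H^*(Z)$ is finite-dimensional, then $N=H_G^*(Z)$ is finitely generated over $\mathbb F_p[u]$, and*
$$\operatorname{rank}N+2\dim\ker(u|_N)\le2\dim H^*(Z).$$
*Moreover, $(N/uN)^j=0$ if $H^j(Z)=H^{j-1}(Z)=0$.*

*Proof.* On cochains, $u$ is injective with cokernel $Q=(Z\xrightarrow{1-\zeta}Z)$. Hence $N/uN$ embeds in $H^*(Q)$, and
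$$\dim N/uN+\dim\ker u=\dim H^*(Q)\le2\dim H^*(Z).$$
Since $N$ is bounded below, it is finitely generated. Its rank is $\dim N/uN-\dim\ker u$. ∎

**Lemma 2.** *If $p\nmid m$ and $(A,A')$ is a $\mathbb Z/m$-pair, then*
$$H_G^*\big(S^1\times_{\mathbb Z/m}(A,A')\big)\cong H^*(S^1/G)\otimes H^*(A,A')^{\mathbb Z/m},$$
*and $u$ acts as zero.*

*Proof.* By transfer, the left side is the $\mathbb Z/m$-invariant part of $H_G^*(S^1\times(A,A'))=H^*(S^1/G)\otimes H^*(A,A')$. The class $u$ acts through $H^2(S^1/G)=0$. ∎

Put $\hat H=u^{-1}H^*(BG)$, which has rank two over $\mathbb F_p[u^{\pm1}]$. The localization theorem [tD, III.3] says that, for a finite-dimensional based $G$-complex $X$, restriction gives an isomorphism
$$u^{-1}H_G^*(X,o)\cong\hat H\otimes H^*(X^G,o).$$

### 2.3. A model of the loop space

Identify $M$ with the reduced suspension of $S^e$, and let $\mathcal L\simeq\Lambda$ be the space of continuous loops. Let $Y$ be the space of finite collections of disjoint closed arcs in $S^1$, each labelled by a point of $S^e$. Arcs labelled by the base point are deleted.

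Running through the labelled meridian on each arc defines an $S^1$-map $Y\to\mathcal L$, which is a weak equivalence. The filtration $Y_k$ by the number of arcs splits in homology, and its quotients are equivariantly equivalent to $S^1_+\wedge_{\mathbb Z/k}(S^e)^{\wedge k}$. See [B, C]. Thus
$$W:=H^*(\mathcal L,o)=\bigoplus_{k\ge1}W_k,\qquad W_k\cong H^*(Y_k,Y_{k-1}).$$
If $(k-1)e$ is even, $W_k$ has one generator in each of the degrees $ke$ and $ke+1$. Otherwise $W_k=0$. Different $W_k$ occupy different degrees, since $e\ge2$.

Two further properties are immediate from the model.

* $(Y_k)^G\cong Y_{\lfloor k/p\rfloor}$, compatibly with $\mathcal L^G\cong\mathcal L$.
* A based self-map of $S^e$ of degree $a$ acts on $Y$ and $\mathcal L$, commutes with $G$, and multiplies $W_k$ by $a^k$.

## 3. Common index jumps

We need common index jumps that occur with bounded gaps and avoid multiples of $p$.

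Let $c$ be any slope and put $R=(2n+3)/c$. Prime geodesics of slope $c$ have $L>e/c$, because $\hat\imath>e$. Fix $\varepsilon>0$ such that $c\varepsilon<1/4$, $2\varepsilon<L$ for all prime geodesics, and $\varepsilon<L-e/c$ for those of slope $c$.

**Lemma 3.** *For every sufficiently large prime $p$ there are unbounded sets $\mathcal T,\mathcal T^*\subset(2e/c)\mathbb N$ with bounded gaps, such that the following hold for $T\in\mathcal T\cup\mathcal T^*$ and $d=cT$.*

* **(J1)** *Every prime geodesic has exactly one iterate with length in $(T-\varepsilon,T+\varepsilon)$. We call it the central iterate.*
* **(J2)** *Geodesics of slope $c$ with length in $[T+\varepsilon,T+R]$ have index at least $d+n-2$.*
* **(J3)** *Geodesics with length in $[T-R,T+R]$ have multiplicity prime to $p$. If $k$ is an integer and $ke/c$ lies in this interval, then $p\nmid k$.*
* **(J4)** *If a prime geodesic has central iterate longer than $T$ at some $T\in\mathcal T$, then at every $T^*\in\mathcal T^*$ its central iterate is shorter than $T^*$.*

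*Proof.* For a prime geodesic $\gamma$, Bott's formula reads $i(\gamma^m)=\sum_{z^m=1}I(z)$ [Lo, Theorem 9.2.1]. Here $I$ is constant on the arcs between finitely many points $\exp(2\pi\sqrt{-1}\,\theta)$, with $\theta\in[0,1)$. Write $I$ as a linear combination of a constant, sawtooth functions and indicators of points. This gives
$$i(\gamma^m)=m\hat\imath(\gamma)+\sum_\theta\Big(A_\theta\big(\{m\theta\}-\tfrac12\big)+B_\theta\mathbf 1_{m\theta\in\mathbb Z}\Big)\tag{2}$$
with constants $A_\theta,B_\theta$.

Let $\|\cdot\|$ denote distance to $\mathbb Z$. Let $\mathcal R_\delta$ consist of those $T\in(2e/c)\mathbb N$ with $\|T/L(\gamma)\|<\delta$ and $\|T\theta/L(\gamma)\|<\delta$ for all prime $\gamma$ and their angles $\theta$. It is a set of return times of a torus rotation, so it has bounded gaps.

Take $\delta$ small and $T\in\mathcal R_\delta$. Then (J1) holds, and the central iterate $\gamma^m$ satisfies $\|m\theta\|<2\delta$. In particular $m\theta\in\mathbb Z$ for rational $\theta$. For $\gamma$ of slope $c$ and $1\le l\le(R+\varepsilon)/L(\gamma)$, formula (2) gives
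$$i(\gamma^{m+l})-i(\gamma^l)=m\hat\imath(\gamma)+O(\delta)=d+O(\delta).$$
The left side and $d$ are integers, so they are equal. This proves (J2). We also take $\delta$ so small that $T/L(\gamma)\in\mathbb Z$ for all $T\in\mathcal R_\delta$ whenever $cL(\gamma)$ is rational.

Choose $T_0\in\mathcal R_{\delta/4}$ with $T_0>R+\varepsilon$. Choose $\delta'<\delta/4$ with $2\delta'$ smaller than every nonzero $\|T_0/L(\gamma)\|$. Put $T_0^*=T_1-T_0$, where $T_1\in\mathcal R_{\delta'}$ is so large that $T_0^*>R+\varepsilon$. Define
$$\mathcal T=T_0+p\,\mathcal R_{\delta'/p},\qquad\mathcal T^*=T_0^*+p\,\mathcal R_{\delta'/p}.$$
Both sets lie in $\mathcal R_\delta$. For each $\gamma$, the signed distance from $T/L(\gamma)$ to $\mathbb Z$ either vanishes on both sets or has opposite signs on them. This gives (J4).

Finally, let $P$ be $e/c$ or the length of a prime geodesic. Elements of $p\,\mathcal R_{\delta'/p}$ lie within $\varepsilon$ of $pP\mathbb Z$. So (J3) holds once $pP>\max(T_0,T_0^*)+R+\varepsilon$ for every such $P$. ∎

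**Fix a prime $p\ge7$ for which Lemma 3 holds for every slope.**

## 4. The cohomology of sublevel sets

This section proves a sublinear filling estimate and a form of the resonance theorem of Hingston and Rademacher [HR]. For Riemannian metrics and $\mathbb F_2$ coefficients, stronger uniform estimates appear in [O, CDZ], also by cutting and concatenating loops. We need Finsler metrics and odd $p$, so we give a complete proof.

Let $\Omega\subset\Lambda$ be the loops based at $o$, and put $\Omega^t=\Omega\cap\Lambda^t$. "At level $t$" means in the homology of the sublevel set $\{L<t\}$. Concatenation adds levels. The letter $C$ denotes constants independent of levels, degrees and the integer $k$ below. Constants $C_k$ may depend on $k$.

Cover $M$ by enlarged open hemispheres $U_\pm$, so that $U_0=U_+\cap U_-$ deformation retracts to an equator $S\ni o$. Choose $H^1$ paths $\eta_\pm(z)$ from $o$ to $z$, continuous in $z\in\overline{U}_\pm$ and constant for $z=o$. A bar over a path denotes reversal. These paths and their reverses have bounded length.

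The clutching map $w(z)=\eta_-(z)\bar\eta_+(z)$ defines a class $x=w_*[S]$ of degree $e$. By the Bott–Samelson theorem, $H_*(\Omega)=\mathbb F_p[x]$. Also $\bar w_*[S]=\pm x$ in $H_*(\Omega)$.

Let $a_k$ be the infimum of the levels at which $x^k$ is represented. This sequence is subadditive, so $\rho=\lim a_k/(ke)\ge0$ exists.

Let $\varphi(j)$ be the infimum of those $b\ge0$ such that, for all $t$, every class in $\ker(H_j(\Omega^t)\to H_j(\Omega))$ vanishes at level $t+b$. Put $\varphi(j)=0$ for $j<0$.

**Lemma 4.** *$\varphi(j)$ is finite, and $\varphi(j)/j\to0$.*

*Proof.* Let $X\in H_j(\Omega^t)$ vanish in $H_j(\Omega)$. Let $E$ be the space of pairs $(\alpha,\beta)$, where $\alpha$ runs from $o$ to some point $z$ and $\beta$ runs from $z$ to $o$. Filter $E$ by total length. Write $E_\pm,E_0$ for its parts over $U_\pm,U_0$. Define
$$\pi_\pm:E_\pm\to\Omega\times\Omega,\qquad\pi_\pm(\alpha,\beta)=\big(\alpha\bar\eta_\pm(z),\,\eta_\pm(z)\beta\big).$$
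Put $\psi(z,\alpha,\beta)=(\alpha w(z),\bar w(z)\beta)$. On $E_0$, the map $\pi_+$ is homotopic to $\psi\circ(z,\pi_-)$. These maps and this homotopy increase length by at most $C$.

The maps $\gamma\mapsto(\gamma,o)$ and $\gamma\mapsto(o,\gamma)$ from $\Omega^t$ to $E^t$ are homotopic, by moving the cutting time. By Mayer–Vietoris, some $V\in H_j(E_0^t)$ therefore maps to $X\times1-1\times X$ in $E_+^t$ and to zero in $E_-^t$. The second property gives
$$(z,\pi_-)_*V=[S]\times V',\qquad V'\in H_{j-e}\big((\Omega\times\Omega)^{s}\big),\quad s=t+C.$$
Write the image of $V'$ in $H_*(\Omega^s)\otimes H_*(\Omega)$ as $\sum_iX_i\otimes x^i$. The diagonal of $S$ sends $[S]$ to $[S]\times1+1\times[S]$. Applying $\psi_*$ gives
$$X\otimes1=\sum_i\big(\pm X_ix\otimes x^i\pm X_i\otimes x^{i+1}\big)$$
in $H_*(\Omega^{t+C})\otimes H_*(\Omega)$, since $1\otimes X$ vanishes there.

Comparing coefficients, $X=\pm X_0x$ and $X_{i-1}=\pm X_ix$ at level $t+C$. Hence, for each $k\ge1$,
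$$X=\pm X_{k-1}x^k\quad\text{at level }t+C_k.\tag{3}$$

Next we lower the level of $X_{k-1}$. For $a=a_{k-1}$ we have
$$(\Omega\times\Omega)^s\subset(\Omega^{s-a}\times\Omega)\cup(\Omega^s\times\Omega^a).$$
So $V'$ maps to zero in $H_*(\Omega^s,\Omega^{s-a})\otimes H_*(\Omega,\Omega^a)$. The class $x^{k-1}$ is nonzero in $H_*(\Omega,\Omega^a)$, because any cycle in $\Omega^a$ lies in a lower sublevel. Therefore $X_{k-1}$ comes from a class $X'\in H_{j-ke}(\Omega^{s-a})$.

By (3), and since $\mathbb F_p[x]$ is a domain, $X'$ vanishes in $H_*(\Omega)$. Represent $x^k$ by a class $x_k$ at level $a_k+1$. After enlarging $C_k$, we have $X=\pm X'x_k$ at level $t+C_k$. Since $a_k\le a_{k-1}+a_1$, it follows that
$$\varphi(j)\le\max\{C_k,\ \varphi(j-ke)+C\}.$$
The case $k=1$ gives finiteness. In general we get $\limsup\varphi(j)/j\le C/(ke)$ for every $k$. ∎

**Lemma 5.** *Fix $0<y<y'$. For all large $j$:*

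* *if $y'<\rho$, the map $H_j(\Lambda^{yj})\to H_j(\Lambda^{y'j})$ is zero;*
* *if $y>\rho$, the map $H_j(\Lambda,\Lambda^{yj})\to H_j(\Lambda,\Lambda^{y'j})$ is zero.*

*Proof.* First replace $\Lambda$ by $\Omega$, and allow any degree $q\in[j-n,j]$. In the first case $H_q(\Omega^{yj})\to H_q(\Omega)$ is zero for large $j$, and Lemma 4 applies. In the second case this map is onto. Then at both levels the relative group is naturally the kernel of the corresponding map in degree $q-1$, and Lemma 4 applies again.

For $U\in\{U_+,U_-,U_0\}$, the paths $\eta_\pm$ give a homotopy equivalence $\{\gamma:\gamma(0)\in U\}\simeq U\times\Omega$. Its maps and homotopies increase length by at most $C$. By Künneth, both assertions hold for these three spaces in degrees $j$ and $j-1$.

Now use the absolute or relative Mayer–Vietoris sequence, and fix $y''\in(y,y')$. The boundary of a class at level $yj$ vanishes at level $y''j$. At that level the class comes from the parts over $U_\pm$. So it vanishes at level $y'j$. ∎

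**Proposition 6.** *There are a slope $c$ and a number $t_0$ such that the following hold for $t\ge t_0$.*

(a) *Suppose $|j-\sigma t|>n+1$ for every slope $\sigma$. Then $H^j(\Lambda^t)=0$ if $j>ct$, and $H^j(\Lambda,\Lambda^t)=0$ if $j<ct$.*

(b) *The restriction $H^j(\Lambda)\to H^j(\Lambda^t)$ is zero if $j\ge ct+n+2$, and injective if $j\le ct-n-2$.*

*Proof.* By §2.1 and (1), a geodesic of slope $\sigma$ and length $s$ contributes homology only in degrees within $n$ of $\sigma s$. Hence the inclusion maps for $H_j(\Lambda^s)$ and $H_j(\Lambda,\Lambda^s)$ are isomorphisms along each component of
$$O_j=\{s>0:|j-\sigma s|>n+1\text{ for all slopes }\sigma\}.$$

Call the components of $(0,\infty)\setminus\{1/\sigma:\sigma\text{ a slope}\}$ *gaps*. For large $j$, the components of $O_j$ correspond to the gaps. By Lemma 5, for large $j$, we have $H_j(\Lambda^s)=0$ on a component whose gap meets $(0,\rho)$. Likewise $H_j(\Lambda,\Lambda^s)=0$ on a component whose gap meets $(\rho,\infty)$. On the first component, $H_j(\Lambda^s)=H_j(M)=0$ in any case.

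Since $H_j(\Lambda)\ne0$ for infinitely many $j$, no gap can give both vanishing statements. So $\rho$ is not zero and lies in no gap. That is, $\rho=1/c$ for a slope $c$. This proves (a) for all large $j$ and all $t>0$.

For large $j$, part (b) follows by using (a) at the levels $(j\mp(n+2))/c$. For the finitely many remaining $j$, a large $t$ lies in the unbounded component of $O_j$. There $H_j(\Lambda,\Lambda^t)=\varinjlim_s H_j(\Lambda,\Lambda^s)=0$, which gives both (a) and (b). ∎

From now on $c$ is this slope.

## 5. Morse equalities from Smith theory

Let $\tau_k\subset C^*(\mathcal L,o)$ consist of all cochains of degree at most $ke$ and all cocycles of degree $ke+1$. It is a $G$-subcomplex with cohomology $W_{\le k}$. The restriction $\tau_k\to C^*(Y_k,o)$ is a quasi-isomorphism. Using this for $k$ and $k-1$ gives
$$H_G^*(\tau_k/\tau_{k-1})\cong H_G^*(Y_k,Y_{k-1}).\tag{4}$$

Let $Z(t,k)$ be the cone of the restriction $\tau_k\to C^*(\Lambda^t,o)$. It is graded so that
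$$H^j(\tau_k)\to H^j(\Lambda^t,o)\to H^j(Z(t,k))\to H^{j+1}(\tau_k)$$
is exact. Define
$$Z(t)=Z\big(t,\lfloor ct/e\rfloor\big),\qquad D(t)=\dim H^*(Z(t)),\qquad N(t)=H_G^*(Z(t)).$$

Call the numbers $ke/c$, $k\ge1$, *marks*. An *event* is a mark or the length of a closed geodesic. Other positive numbers are *regular*. Events form a locally finite set, and $D(t)$ and $N(t)$ do not change between events.

**Lemma 7.** *$D(t)$ is bounded for $t\ge t_0$. For such $t$, we have $(N(t)/uN(t))^j=0$ unless $|j-\sigma t|\le n+3$ for some slope $\sigma$.*

*Proof.* Put $k=\lfloor ct/e\rfloor$. For $j>ke$, the group $H^j(Z(t))$ is a quotient of $H^j(\Lambda^t)$. For $j\le ke$, it is isomorphic to $H^{j+1}(\Lambda,\Lambda^t)$. Only boundedly many geodesics contribute to any one degree, so by §2.1 these groups have uniformly bounded dimension.

By Proposition 6(a), $H^j(Z(t))=0$ unless $|j-\sigma t|\le n+2$ for some slope $\sigma$. This bounds $D(t)$. The second assertion follows from Lemma 1. ∎

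**Lemma 8.** *If $t/p\ge t_0$, then $\operatorname{rank}N(t)=2D(t/p)$.*

*Proof.* Put $k=\lfloor ct/e\rfloor$ and $k'=\lfloor k/p\rfloor=\lfloor ct/(pe)\rfloor$. Let
$$B=\bigoplus_lB_l=\ker\big(W\to H^*(\Lambda^{t/p},o)\big),\qquad B_l\subset W_l.$$
By Proposition 6(b) and $e\ge2$,
$$B_l=0\quad(l\le k'-3),\qquad B_l=W_l\quad(l\ge k'+4).\tag{5}$$

Restriction to $\mathcal L^G$ gives a map $u^{-1}H_G^*(\tau_k)\to\hat H\otimes W$. Its projection to $\hat H\otimes W_{\le k'}$ is the localization isomorphism for $Y_k$. So its image is the graph of a map
$$\Phi:\hat H\otimes W_{\le k'}\to\hat H\otimes W_{>k'}.$$
Take a based self-map of $S^e$ whose degree is a primitive root modulo $p$. It preserves $\tau_k$ and commutes with restriction to the fixed set, hence with $\Phi$. Comparing eigenvalues, $\Phi$ sends $\hat H\otimes W_l$ into the summands with index $l'>k'$ and $l'\equiv l\pmod{p-1}$. Since $p-1\ge6$, (5) gives
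$$\Phi(\hat H\otimes B_{\le k'})\subset\hat H\otimes B.\tag{6}$$

By localization for $\Lambda^t$, the map $u^{-1}H_G^*(\tau_k)\to u^{-1}H_G^*(\Lambda^t,o)$ becomes
$$\hat H\otimes W_{\le k'}\to\hat H\otimes H^*(\Lambda^{t/p},o),\qquad v\mapsto(v+\Phi v)|_{\Lambda^{t/p}}.$$
By (6), and because $B$ is graded, its kernel is exactly $\hat H\otimes B_{\le k'}$. So the ranks of its kernel and cokernel are twice the dimensions of the kernel and cokernel of $W_{\le k'}\to H^*(\Lambda^{t/p},o)$. The former add up to $\operatorname{rank}N(t)$. The latter add up to $D(t/p)$. ∎

**Proposition 9.** *There is a nonempty open interval $I\subset(t_0,\infty)$ such that $u$ is injective on $N(t)$ for every regular $t\in p^aI$ and every integer $a\ge1$.*

*Proof.* By Lemma 7, $D$ has a maximum $D_{\max}$ over regular $t>t_0$. It is attained on an open interval $I$.

If $t$ is regular, so is $t/p$. If moreover $t/p>t_0$ and $D(t/p)=D_{\max}$, then Lemmas 1 and 8 give
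$$2D_{\max}+2\dim\ker(u|_{N(t)})\le2D(t)\le2D_{\max}.$$
Thus $D(t)=D_{\max}$ and $u$ is injective. Induct on $a$. ∎

Put $b_j(t)=\dim N(t)^j$. For an event $\ell$, let $\ell^\pm$ denote regular values just after and just before $\ell$. Define
$$g_j(\ell)=\sum_{L(\gamma)=\ell}\big(\dim\bar H^j(\gamma)+\dim\bar H^{j+1}(\gamma)\big).$$
Put $h_j(\ell)=1$ if $\ell=ke/c$, $W_k\ne0$ and $j\in\{ke-1,ke\}$. Otherwise put $h_j(\ell)=0$.

**Proposition 10 (Morse equalities).** *Let $\ell$ be an event in $p^aI$, with $a\ge1$. Suppose all geodesics of length $\ell$ have multiplicity prime to $p$, and that $p\nmid k$ if $\ell$ is the mark $ke/c$. Then*
$$b_j(\ell^-)-b_j(\ell^+)=g_j(\ell)-h_j(\ell),\tag{7}$$
$$b_j(\ell^-)\le b_{j+2}(\ell^+),\qquad b_j(\ell^+)\le b_{j+2}(\ell^-).\tag{8}$$

*Proof.* Put $k_\pm=\lfloor c\ell^\pm/e\rfloor$ and $N'=H_G^*(Z(\ell^-,k_+))$. Both complexes $Z(\ell^\pm)$ map to $Z(\ell^-,k_+)$. The third terms in the resulting long exact sequences are $H_G^*(\Lambda^{\ell^+},\Lambda^{\ell^-})$ and $H_G^*(\tau_{k_+}/\tau_{k_-})$.

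By Lemma 2 and (4), $u$ annihilates these terms. Their maps to the torsion-free modules $N(\ell^\pm)$ therefore vanish. We obtain exact sequences
$$0\to N(\ell^+)^j\to (N')^j\to H_G^{j+1}(\Lambda^{\ell^+},\Lambda^{\ell^-})\to0,$$
$$0\to N(\ell^-)^j\to (N')^j\to H_G^{j+1}(\tau_{k_+}/\tau_{k_-})\to0.$$
By Lemma 2, the right-hand terms have dimensions $g_j(\ell)$ and $h_j(\ell)$. This proves (7).

The sequences also show that $uN'\subset N(\ell^+)\cap N(\ell^-)$. Thus $u$ maps each of the two submodules injectively into the other, which proves (8). ∎

## 6. Proof of Theorem C

### The window

The intervals $p^aI$ become arbitrarily long. So each of $\mathcal T$ and $\mathcal T^*$ contains arbitrarily large $T$ whose window $J=[T-R,T+R]$ lies in one of them. Fix such a $T$, and write $d=cT=ke$, with $k$ even. By (J3), Proposition 10 applies to every event in $J$.

We only use $b_j$ and $g_j$ for $d-3n-4\le j\le d+n+1$. Take $T$ so large that $|\sigma t-d|>5n+10$ for all $t\in J$ and all slopes $\sigma\ne c$. Then only geodesics of slope $c$ contribute to these $g_j$. For regular $t\in J$, Proposition 9 and Lemma 7 give, in this range of degrees,
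$$b_{j-2}(t)\le b_j(t),\quad\text{with equality if }|j-ct|>n+3.\tag{9}$$

Choose regular values $t_1<t_2<T<t_3<t_4$ in $J$ as follows. The values $t_1,t_4$ are within $1/c$ of the two ends of $J$. The values $t_2,t_3$ lie in $(T-\varepsilon,T+\varepsilon)$ and enclose the lengths of all central iterates.

By (J1) and the choice of $\varepsilon$,
$$\text{no geodesic of slope }c\text{ has length in }[T-e/c,\,t_2]\cup[t_3,\,T+e/c].\tag{10}$$
Since $k$ is even, $W_{k-1}$ and $W_{k+1}$ are nonzero. Hence
$$h_{d-n}(T-e/c)=1,\qquad h_{d+n-1}(T+e/c)=1.\tag{11}$$

### Step 1: a geodesic of extreme degree

Put $q=d+n-1$ and $\ell=T+e/c$. By (7), (8), (10) and (11),
$$b_q(\ell^-)+1=b_q(\ell^+)\le b_{q+2}(\ell^-).$$
On the other hand, $b_q(t_1)=b_{q+2}(t_1)$ by (9).

At events before $\ell$ we have $h_q=h_{q+2}=0$. So at each of them the difference $b_{q+2}-b_q$ changes by $g_q-g_{q+2}$. Some event in $(t_1,\ell)$ must therefore have $g_q>0$.

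Thus there is a geodesic $\gamma_{\rm top}$ of slope $c$ with $\bar H^q\ne0$ or $\bar H^{q+1}\ne0$. By (10), its length is less than $T+\varepsilon$. By (1),
$$d+e\le i(\gamma_{\rm top})+\nu(\gamma_{\rm top})\le cL(\gamma_{\rm top})+e<d+e+1.$$
Hence $L(\gamma_{\rm top})\ge T$, so $\gamma_{\rm top}$ is central. Also $i+\nu=d+e$ for this geodesic. By §2.1, *$\bar H^*(\gamma_{\rm top})$ is concentrated in degree $d+n-1$.*

### Step 2: another $n-1$ geodesics

Call a central iterate of slope $c$ *low* if its $\bar H^*$ is nonzero in some degree at most $d+n-3$. By Step 1, $\gamma_{\rm top}$ is not low.

Put $j_0=d-3n-4$. By (1) and the definition of $R$, both $g_{j_0}$ and $h_{j_0}$ vanish on $J$. So $b_{j_0}$ is constant on the regular values in $J$. For $j\ge j_0$ with $j\equiv j_0\pmod 2$, put
$$r_j(t)=b_j(t)-b_{j_0}(t).$$
These numbers are nonnegative, nondecreasing in $j$, and satisfy (7) and (8). Let
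$$\mathcal J=\{d-n,\ d-n+2,\ \dots,\ d+n-4\}.$$
Let $\mu(t)$ be the least $j\in\mathcal J$ with $r_j(t)>0$. If there is none, put $\mu(t)=d+n-2$. We record three facts.

(i) *$\mu(t_2)=d-n$.* By (7), (10) and (11), $r_{d-n}$ increases at $T-e/c$. By (7) and (10), it does not decrease between there and $t_2$.

(ii) *$\mu(t_3)=d+n-2$.* Let $j\in\mathcal J$. By (9), $r_j(t_4)=0$. By (J2) and (10), $g_j$ vanishes at all events in $(t_3,t_4)$. So (7) gives $r_j(t_3)\le r_j(t_4)=0$.

(iii) *At an event $\ell\in(t_2,t_3)$, $\mu$ increases by at most two. If it increases, there is a low geodesic of length $\ell$.* The first assertion follows from (8). If $\mu$ increases from $j$, then $r_j(\ell^-)>0=r_j(\ell^+)$. So $g_j(\ell)>0$ by (7), and $j+1\le d+n-3$.

The total increase of $\mu$ from $t_2$ to $t_3$ is $2(n-1)$. So there are $n-1$ low geodesics with pairwise different lengths. Together with $\gamma_{\rm top}$, they give $n$ distinct central iterates. By (J1), their underlying prime geodesics are distinct.

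An isometry relating two of these prime geodesics would relate their central iterates, preserving length and local cohomology. The low ones have different lengths, and $\gamma_{\rm top}$ is not low. So there is no such isometry. This proves part 1.

### Step 3: odd dimensions

Assume the hypotheses of part 2. Now $e$ is even, so $W_k\ne0$. Hence $h_{d-1}(T)=1$, and $d-1\in\mathcal J$.

Put $\mu_\pm=\mu(T^\pm)$. By (i)–(iii), there are at least $(\mu_--d+n)/2$ low geodesics shorter than $T$. There are at least $(d+n-2-\mu_+)/2$ longer than $T$.

A geodesic of slope $c$ and length $T$ has integer mean index $d$. It therefore has $\nu\le1$ and $\dim\bar H^*\le1$.

*Case 1: $\mu_+>d-1$.* Each geodesic of slope $c$ and length $T$ contributes at most one to $\sum_{j\in\mathcal J}g_j(T)$, and it contributes only if it is low. By (7), the number of low geodesics of length $T$ is thus at least
$$\sum_{j\in\mathcal J,\ j<\mu_+}g_j(T)=\sum_{j\in\mathcal J,\ j<\mu_+}\big(r_j(T^-)+h_j(T)\big)\ge\frac{\mu_+-\mu_-}{2}+1.$$
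Adding the three counts gives at least $n$ low geodesics. With $\gamma_{\rm top}$, we obtain $n+1$ prime closed geodesics.

*Case 2: $\mu_+\le d-1$.* At least $(n-1)/2$ low geodesics are longer than $T$. The geodesic $\gamma_{\rm top}$ is also longer than $T$. Otherwise it would have mean index $d$ and give equality on the right of (1), forcing $\nu\ge e\ge2$. So at least $(n+1)/2$ prime geodesics have central iterate longer than $T$.

Apply this dichotomy at one $T\in\mathcal T$ and one $T^*\in\mathcal T^*$. If Case 1 occurs at either, we are done. Otherwise we have two sets of at least $(n+1)/2$ prime geodesics, and they are disjoint by (J4). This proves part 2. ∎

## References

[A] D. V. Anosov, Geodesics in Finsler geometry, *Proc. ICM (Vancouver, 1974)*, vol. 2.

[B] C.-F. Bödigheimer, Stable splittings of mapping spaces, in *Lecture Notes in Math.* 1286, Springer, 1987.

[BL] V. Bangert, Y. Long, The existence of two closed geodesics on every Finsler 2-sphere, *Math. Ann.* 346 (2010).

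[C] R. L. Cohen, A model for the free loop space of a suspension, in *Lecture Notes in Math.* 1286, Springer, 1987.

[CDZ] Z. Chen, S. Deng, H. Zhang, Infinitely many closed geodesic images on simply connected compact rank-one symmetric spaces, arXiv:2610.21054.

[CGG] E. Çineli, V. L. Ginzburg, B. Z. Gürel, Closed orbits of dynamically convex Reeb flows: towards the HZ- and multiplicity conjectures, arXiv:2410.13093.

[D] H. Duan, Non-hyperbolic closed geodesics on positively curved Finsler spheres, arXiv:1508.05577.

[DD] G. Dong, H. Duan, Multiplicity and non-hyperbolicity of closed geodesics on pinched Finsler spheres, arXiv:2611.39404.

[DLW] H. Duan, Y. Long, W. Wang, The enhanced common index jump theorem for symplectic paths and non-hyperbolic closed geodesics on Finsler manifolds, *Calc. Var. PDE* 55 (2016).

[DX] H. Duan, D. Xie, On the minimal number of closed geodesics on positively curved Finsler spheres, arXiv:2406.15705.

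[GM] D. Gromoll, W. Meyer, Periodic geodesics on compact Riemannian manifolds, *J. Differential Geom.* 3 (1969).

[HR] N. Hingston, H.-B. Rademacher, Resonance for loop homology of spheres, *J. Differential Geom.* 93 (2013).

[K] A. B. Katok, Ergodic perturbations of degenerate integrable Hamiltonian systems, *Izv. Akad. Nauk SSSR* 37 (1973).

[Lo] Y. Long, *Index Theory for Symplectic Paths with Applications*, Birkhäuser, 2002.

[Lu] G. Lu, Splitting lemmas for the Finsler energy functional on the space of $H^1$-curves, *Proc. London Math. Soc.* 113 (2016).

[LZ] Y. Long, C. Zhu, Closed characteristics on compact convex hypersurfaces in $\mathbb R^{2n}$, *Ann. of Math.* 155 (2002).

[O] OpenAI, Infinitely many closed geodesic images on every Riemannian sphere, preprint, September 2026, github.com/openai/math.

[R1] H.-B. Rademacher, *Morse-Theorie und geschlossene Geodätische*, Bonner Math. Schriften 229, 1992.

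[R2] H.-B. Rademacher, A sphere theorem for non-reversible Finsler metrics, *Math. Ann.* 328 (2004).

[R3] H.-B. Rademacher, Existence of closed geodesics on positively curved Finsler manifolds, *Ergodic Theory Dynam. Systems* 27 (2007).

[tD] T. tom Dieck, *Transformation Groups*, de Gruyter, 1987.

[W1] W. Wang, On a conjecture of Anosov, *Adv. Math.* 230 (2012).

[W2] W. Wang, Multiple closed geodesics on positively curved Finsler manifolds, *Adv. Nonlinear Stud.* 19 (2019).

[W3] W. Wang, Elliptic closed geodesics on non-negatively curved Finsler manifolds, arXiv:2610.25579.

[Z] W. Ziller, Geometry of the Katok examples, *Ergodic Theory Dynam. Systems* 3 (1983).
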